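\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\def\smallsection#1{\smallskip\noindent\textbf{#1}.}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{defi}[prop]{Definition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{claim}[prop]{Claim}
\numberwithin{equation}{section}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Var}{Var}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathbb M}
\renewcommand{\P}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\e}{\varepsilon}

\title{A Circular Law for Random Quantum Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

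\begin{document}

\begin{abstract}
The eigenvalues of a random quantum channel of Kraus rank $d$, multiplied by $\sqrt d$, are shown to obey the circular law almost surely whenever $d$ tends to infinity with the dimension. This was conjectured by Bruzda, Cappellini, Sommers and \.Zyczkowski for maximal rank, and by Lancien, Oliveira Santos and Youssef in general. A limit law is also obtained for every fixed $d\ge2$. The proof counts small singular values at a polynomial scale, as Oltman did for perturbed Berezin--Toeplitz operators, but no noise is added.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the limiting eigenvalue distribution of a random quantum channel. The polynomial cutoff for small singular values follows Oltman's Weyl law \cite{Olt} for randomly perturbed Berezin--Toeplitz operators. Here the operator is a sum of tensor products, and it is left unperturbed.

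A quantum channel is a map on $N\times N$ matrices of the form
\[
\Phi(v)=\sum_{i=1}^dK_ivK_i^*,\qquad \sum_{i=1}^dK_i^*K_i=1 .
\]
The least possible $d$ is its Kraus rank, which is at most $N^2$. The constraint says that the column with blocks $K_i$ is an isometry $\C^N\to\C^{dN}$, and a random channel is obtained by drawing this isometry from Haar measure. For example, if $d=1$, then $\Phi$ is unitary and its $N^2$ eigenvalues lie on a circle. If $d=N^2$, then $\Phi$ is uniformly distributed in the convex body of all channels.

For $d=N^2$, Bruzda, Cappellini, Sommers and \.Zyczkowski \cite{BCSZ} conjectured that $N\Phi$ has the spectral statistics of a real Ginibre matrix, and in particular that its eigenvalues fill the unit disc $\mathbb D$ uniformly. Lancien, Oliveira Santos and Youssef \cite[Section 1]{LOY} conjectured this circular law for $\sqrt d\,\Phi$ in every regime $d\to\infty$, both in this model and when the $K_i$ are independent Ginibre matrices. Fixed $d$ was studied numerically and heuristically in \cite{SRCP}.

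The rigorous results known to us concern norms or self-adjoint problems. Spectral gaps for the two models are proved in \cite{GJN} and \cite{LP}. Aubrun and Nechita \cite{AN} found the limiting singular value distribution of the Gaussian model for $d$ of order $N^2$, and \cite{LOY} proves limit laws for Hermitian Kraus operators. For non-self-adjoint polynomials in a fixed number of Gaussian matrices, convergence of the eigenvalue distribution is now known by Cook, Guionnet and Husson \cite{CGH}, Han \cite{Han}, and Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ}. Those theorems do not cover $\sum K_i\otimes\overline{K_i}$. When $d$ is bounded, this matrix is built from only a bounded number of random variables per eigenvalue.

Our main result (Theorem \ref{thm:main}) treats both models, for fixed and for growing rank. It has the following consequence.

\begin{theorem}[\textbf{A Circular Law}]\label{thm:circ}
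Let $\Phi$ be a Haar random channel of Kraus rank $d=d(N)\le N^2$, where $d\to\infty$ at any rate. If $\Lambda\subset\C$ is a Borel set whose boundary has zero area, then almost surely
\[
N^{-2}\,\#\{\Spec(\sqrt d\,\Phi)\cap\Lambda\}\xrightarrow{N\to\infty}\pi^{-1}\operatorname{area}(\Lambda\cap\mathbb D),
\]
where eigenvalues are counted with algebraic multiplicity.
\end{theorem}

The finer predictions of \cite{BCSZ}, such as the distribution of the real eigenvalues, are not addressed here.

In \cite{Olt}, which follows Vogel \cite{Vog} and Hager and Sj\"ostrand \cite{HS}, a Grushin problem isolates the singular values lying below a small negative power of $N$. These are so few that any polynomial lower bound on the least one makes them negligible in the logarithmic potential. There the lower bound is supplied by the added noise. Here it has to come from the Kraus operators, and this is the main new step (Theorem \ref{thm:lsv}). The resolvent is a rational function of the $K_i$, so a very accurate quasimode would survive small changes of the $K_i$, and so would the sizes of its singular values. Together with an expansion property, this forces the quasimode to be a matrix of nearly full rank. A quasimode of such rank cannot survive all small changes.

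This argument is a quantitative relative of Schofield's study of the generic rank of morphisms between quiver representations \cite{Sch}. The use of expansion to spread out quasimodes has a counterpart for sparse matrices in \cite{SSS}. To count small singular values we use Lindeberg's replacement method, the polynomial method of Chen, Garza-Vargas, Tropp and van Handel \cite{CGTV}, and a Dyson equation of the type studied in \cite{AK}.

\smallsection{Outline of Paper} The models and theorems are stated in Section \ref{s:main}, and standard estimates are gathered in Section \ref{s:prelim}. In Section \ref{s:grushin} the error in the logarithmic potential is split into three terms, and Section \ref{s:B1} handles the regularized one. Section \ref{s:exp} proves the expansion property and applies it to quasimodes. Section \ref{s:lsv} bounds the least singular value, and Section \ref{s:end} completes the proofs.

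\smallsection{Notation} Let $\M$ be the space of complex $N\times N$ matrices with the Hilbert--Schmidt inner product, $E_{ab}$ its standard basis, and $\cN=N^2$ its dimension. The operator, trace and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_1$ and $\|\cdot\|_2$. Every normalized trace is called $\tau$, and $\|x\|_{p,\tau}=\tau(|x|^p)^{1/p}$. Singular values are ordered as $s_1\ge s_2\ge\cdots$. For a subspace $F$, $P_F$ is the orthogonal projection and $\iota_F$ the inclusion. Positive constants $C,c$ may change from line to line. They may depend on a fixed $z$ or $R$, but never on $N$, $d$ or $\eta$. We always take $N$ sufficiently large.

\section{Main Result}\label{s:main}

Throughout, $2\le d\le N^2$. A $dN\times N$ matrix $K$ is viewed as a column of blocks $K_1,\dots,K_d\in\M$.

\begin{defi}[\textbf{The Two Models}]
Let $G$ be a $dN\times N$ matrix of independent centered complex Gaussians of variance $(dN)^{-1}$. Put $S=G^*G$ and $V=GS^{-1/2}$. In the Haar model $K=V$, and in the Gaussian model $K=G$. In either case
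\[
\Phi(v)=\sum_iK_ivK_i^*,\qquad T=\sqrt d\,\Phi\cong\sqrt d\sum_iK_i\otimes\overline{K_i},
\]
and $\mu_N$ is the empirical probability measure of the $\cN$ eigenvalues of $T$.
\end{defi}

The matrix $V$ is a Haar isometry and is independent of $S$. The adjoint of $\Phi$ is $\Phi^*(v)=\sum K_i^*vK_i$. Superscripts $H$ and $G$ distinguish the models when needed. Different values of $N$ may be coupled in any way.

The limit for fixed $d$ is described by free probability, for which we refer to \cite{MS}.

\begin{defi}[\textbf{The Limit Measures}]
Let $c_1,\dots,c_d$ be free standard circular elements generating a tracial von Neumann algebra $\mathcal M$. Put $g_i=d^{-1/2}c_i$ and $\mathsf s=\sum g_i^*g_i$, whose spectrum is $[(1-d^{-1/2})^2,(1+d^{-1/2})^2]$. Let $k_i=g_i\mathsf s^{-1/2}$ in the Haar model and $k_i=g_i$ in the Gaussian model. Define
\[
x_d=\sqrt d\sum_ik_i\otimes k_i\in\mathcal M\,\overline\otimes\,\mathcal M .
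\]
Let $\nu_d$ be its Brown measure, that is, the compactly supported probability measure with logarithmic potential $U_d(z)=\tau\log|x_d-z|$. Let $\nu_\infty$ be the uniform probability measure on $\mathbb D$, and $U_\infty$ its logarithmic potential.
\end{defi}

\begin{theorem}[\textbf{Main Theorem}]\label{thm:main}
The following hold in both models.
\begin{enumerate}
\item[(i)] If $d=d(N)\to\infty$, then almost surely $\mu_N\to\nu_\infty$ weakly.
\item[(ii)] If $d\ge2$ is fixed, then almost surely $\mu_N\to\nu_d$ weakly.
\end{enumerate}
Moreover, $\nu_d\to\nu_\infty$ weakly as $d\to\infty$.
\end{theorem}

The estimate that takes the place of the random perturbation is uniform in the Kraus rank.

\begin{theorem}[\textbf{Least Singular Value}]\label{thm:lsv}
For each $R\ge2$ there are $\beta$ and $N_0$ such that in both models, for all $N\ge N_0$ and $2\le d\le N^2$,
\[
\int_{R^{-1}\le|z|\le R}\P\big(s_{\cN}(T-z)\le N^{-\beta}\big)\,d^2z\le N^{-2}.
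\]
\end{theorem}

\section{Probabilistic Preliminaries}\label{s:prelim}

Write $U_\mu(z)=\int\log|z-w|\,d\mu(w)$. The following criterion is standard.

\begin{prop}[\textbf{Convergence from Potentials}]\label{p:pot}
Let $\mu_N$ be random probability measures with $\limsup\int|w|^2d\mu_N<\infty$ almost surely, and let $\nu$ be a compactly supported probability measure. Suppose that for almost every $z$, $U_{\mu_N}(z)\to U_\nu(z)$ almost surely. Then almost surely $\mu_N\to\nu$ weakly.
\end{prop}
\begin{proof}
By Fubini's theorem, almost surely $U_{\mu_N}\to U_\nu$ almost everywhere. The moment bound makes $U_{\mu_N}$ eventually bounded in $L^2_{\rm loc}$, so the convergence holds in $L^1_{\rm loc}$. Now apply the Laplacian.
\end{proof}

\begin{lemma}[\textbf{Norm Bounds}]\label{l:norm}
There is an event $\Omega_N$ with $\P(\Omega_N^c)\le Ce^{-cN}$ on which $S\ge c$, $\|S-1\|\le C_0d^{-1/2}$ for an absolute constant $C_0$, and, in both models,
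\[
\|\Phi(1)\|+\|\Phi^*(1)\|\le C,\qquad\|T\|_{2,\tau}\le C,\qquad\|T^H-T^G\|_{2,\tau}\le Cd^{-1/2}.
\]
\end{lemma}
\begin{proof}
Apply the usual bounds for extreme singular values of Gaussian matrices \cite[Chapter 6]{AS} to $G$, to the row $(G_1,\dots,G_d)$, and to the $N^2\times d$ matrix $\widehat G$ whose columns are the $G_i$. They give the assertions on $S$, as well as $\|\sum G_iG_i^*\|\le C$ and $\|\widehat G\|^2\le CN/d$. Hence $\|T^G\|_{2,\tau}^2=dN^{-2}\|\widehat G^*\widehat G\|_2^2\le C$. The rest follows from $V_i=G_iS^{-1/2}$ and $T^H=T^G(S^{-1/2}\otimes\overline{S^{-1/2}})$.
\end{proof}

By complete positivity, duality and interpolation, on $\Omega_N$ the maps $\Phi$ and $\Phi^*$ are bounded by $C$ for each of the norms $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ on $\M$.

\begin{defi}[\textbf{Regularized Potential}]
For fixed $z\in\C$ and $\eta\ge0$, let
\[
L_\eta(x)=\tfrac12\tau\log\big((x-z)^*(x-z)+\eta^2\big).
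\]
\end{defi}

This quantity decreases to $L_0(x)$ as $\eta\downarrow0$. We have $L_0(T)=U_{\mu_N}(z)$ and $L_0(x_d)=U_d(z)$. Differentiating along a segment gives
\begin{equation}\label{e:lip}
|L_\eta(x)-L_\eta(x')|\le\eta^{-1}\|x-x'\|_{1,\tau}\le\eta^{-1}\|x-x'\|_{2,\tau}.
\end{equation}

\begin{lemma}[\textbf{Variance}]\label{l:var}
In both models, $\Var L_\eta(T)\le C(N\eta)^{-2}$.
\end{lemma}
\begin{proof}
Since $\|\sum H_i\otimes\overline{K_i}\|_2\le\|H\|_2\|K\|_2$, \eqref{e:lip} shows that the gradient of $L_\eta(T)$ in $K$ has norm at most $2\sqrt d\,\|K\|_2/(N\eta)$. Also $\E\|K\|_2^2=N$. Both the law of $G$ and Haar measure on $U(dN)$ satisfy a Poincar\'e inequality with constant $C/(dN)$; see \cite[Chapter 5]{Mec} for the latter.
\end{proof}

\begin{prop}[\textbf{Real Ginibre Matrices}]\label{p:gin}
Let $X$ be an $\cN\times\cN$ matrix of independent centered real Gaussians of variance $\cN^{-1}$. For almost every $z$ and each fixed $\eta\ge0$, $L_\eta(X)$ converges in probability to a number $u_\eta$, and $u_\eta\downarrow u_0=U_\infty(z)$ as $\eta\downarrow0$.
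\end{prop}
\begin{proof}
This is the Hermitized form of the circular law, see \cite[Section 4]{BC}.
\end{proof}

The Poincar\'e inequality gives $\Var L_\eta(X)\le C(\cN\eta)^{-2}$. So $\E L_\eta(X)\to u_\eta$ for fixed $\eta>0$. Using also monotonicity in $\eta$,
\begin{equation}\label{e:gin}
\E L_{\eta}(X)\to U_\infty(z)\qquad\text{whenever }N^{-1}\le\eta=\eta(N)\to0 .
\end{equation}

\section{Reduction by a Grushin Problem}\label{s:grushin}

Let $U=U_\infty$ in case (i) of Theorem \ref{thm:main}, and $U=U_d$ in case (ii). Fix $z\ne0$ such that $U(z)$ is finite and Proposition \ref{p:gin} holds. This excludes a null set.

Let $t_1\le\dots\le t_\cN$ be the singular values of $T-z$, with orthonormal bases satisfying $(T-z)e_j=t_jf_j$. Set
\[
\eta_N=N^{-1/1000},\qquad A=\#\{j:t_j\le\eta_N^{3/2}\}.
\]
As in \cite[Section 5]{Olt}, define $R_+v=(\langle v,e_j\rangle)_{j\le A}$, $R_-a=\sum_{j\le A}a_jf_j$, and
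\[
\mathcal P=\begin{pmatrix}T-z&R_-\\R_+&0\end{pmatrix}:\M\oplus\C^A\to\M\oplus\C^A .
\]
In these bases one reads off that $|\det\mathcal P|=\prod_{j>A}t_j$, and that the lower right block of $\mathcal P^{-1}$ is $E_{-+}=-\diag(t_1,\dots,t_A)$. Thus $U_{\mu_N}(z)-U(z)=B_1+B_2+B_3$, where
\begin{align*}
B_1&=L_{\eta_N^2}(T)-U(z),\\
B_2&=\cN^{-1}\log|\det\mathcal P|-L_{\eta_N^2}(T),\\
B_3&=\cN^{-1}\log|\det E_{-+}|.
\end{align*}

\begin{claim}[\textbf{Bounds on $B_2$ and $B_3$}]\label{c:B23}
If $t_1\ge N^{-\beta}$ with $\beta>0$, then
\[
|B_2|+|B_3|\le\eta_N+C(1+\beta)\big(L_{\eta_N}(T)-L_{\eta_N^2}(T)\big).
\]
\end{claim}
\begin{proof}
Write $\eta=\eta_N$. The ratio $(t_j^2+\eta^2)/(t_j^2+\eta^4)$ is always at least $1$, and is at least $(2\eta)^{-1}$ for $j\le A$. Therefore
\[
A\cN^{-1}\log N\le C\big(L_\eta(T)-L_{\eta^2}(T)\big).
\]
For $j>A$ we have $0\le\log(1+\eta^4/t_j^2)\le\eta$, and for $j\le A$ we have $\eta^4\le t_j^2+\eta^4\le1$. So $|B_2|\le\eta+A\cN^{-1}\log N$. Finally, $|B_3|\le\beta A\cN^{-1}\log N$.
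\end{proof}

\section{Bound on $B_1$}\label{s:B1}

The next claim controls both $B_1$ and the right-hand side in Claim \ref{c:B23}.

\begin{claim}[\textbf{Regularized Potentials Converge}]\label{c:B1}
For $\eta=\eta_N$ and for $\eta=\eta_N^2$, almost surely $L_\eta(T)\to U(z)$.
\end{claim}

We first prove three lemmas. In the first two, $N^{-1}\le\eta\le1$. Then $L_\eta(T)$ has $L^2$ norm $O(\log N)$, so $\Omega_N^c$ contributes $O(e^{-cN})$ to its expectation.

\begin{lemma}[\textbf{Many Kraus Operators}]\label{l:many}
$|\E L_\eta(T)-\E L_\eta(X)|\le C\eta^{-3}d^{-1/2}$.
\end{lemma}
\begin{proof}
By Lemma \ref{l:norm} and \eqref{e:lip}, it is enough to treat the Gaussian model. There $\E T=\sqrt d\,\Pi$, where $\Pi v=\tau(v)1$ is a projection of rank one. As $\|\E T\|_{1,\tau}=\sqrt d/N^2\le d^{-1/2}$, we may replace $T$ by
\[
T-\E T=d^{-1/2}\sum_iZ_i,\qquad Z_i(v)=d\,G_ivG_i^*-\Pi v .
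\]
The $Z_i$ are independent and centered, with $\E\|Z_i\|^3\le C$. In an orthonormal basis $(h_a)$ of Hermitian matrices their entries are real, and by Wick's formula
\[
\E\,(Z_i)_{ab}(Z_i)_{a'b'}=N^{-2}\Tr(h_ah_{a'})\Tr(h_bh_{b'})=\cN^{-1}\delta_{aa'}\delta_{bb'}.
\]
This is the covariance of $X$, and $\E\|X\|^3\le C$.

For a matrix $Y$ we have $L_\eta(Y)=(2\cN)^{-1}\log|\det(\mathcal H-i\eta)|$, where $\mathcal H$ has zero diagonal blocks and off-diagonal blocks $Y-z$ and $(Y-z)^*$. Hence $|\partial_t^3L_\eta(Y+tZ)|\le2\eta^{-3}\|Z\|^3$ for real $t$. Replace the $Z_i$ one at a time by independent copies of $X$. By Taylor's formula, each of the $d$ steps changes the expectation by at most $C\eta^{-3}d^{-3/2}$. The final matrix has the law of $X$.
\end{proof}

\begin{lemma}[\textbf{Few Kraus Operators}]\label{l:few}
If $d\le N^{1/60}$, then
\[
|\E L_\eta(T)-L_\eta(x_d)|\le Cd^3\eta^{-2}N^{-1/10}.
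\]
\end{lemma}
\begin{proof}
We use the method of \cite{CGTV}. Let $q=\lfloor N^{1/10}\rfloor$. Choose a compact interval $I\subset(0,\infty)$, independent of $d$ and $N$, containing $\Spec\mathsf s$ and, on $\Omega_N$, $\Spec S$. In the Gaussian model put $p=1$. In the Haar model, Jackson's theorem gives a real polynomial $p$ of degree at most $q$ with $|p(t)-t^{-1/2}|\le C/q$ on $I$.

Keep $d$ and $p$ fixed and let the size vary. Define $T_n$ like $T$, using $K=Gp(S)$ with $G$ of size $dn\times n$. Define $T_\infty$ like $x_d$, using $k_i=g_ip(\mathsf s)$. Put $Q_n=(T_n-z)^*(T_n-z)$. Since $\|T_n\|\le d^{3/2}\|K\|^2$, some $b=Cd^3$ bounds $\|Q_\infty\|$ and, on $\Omega_n$, $\|Q_n\|$. By Jackson's theorem there is a real polynomial $h$ of degree at most $q$ such that
\[
\max_{[0,b]}\big|h(t)-\tfrac12\log(t+\eta^2)\big|\le Cb\eta^{-2}/q,\qquad h_0:=\max_{[0,b]}|h|\le Cb\eta^{-2}.
\]

The quantity $\tau h(Q_n)$ is a linear combination, with coefficients independent of $n$, of products $\tau(w_1)\overline{\tau(w_2)}$. Here $w_1,w_2$ are words in the $G_i,G_i^*$ of total length at most $D=4q(2q+1)$. The genus expansion \cite[Chapter 1]{MS} therefore gives a polynomial $\varphi$ of degree at most $D$ with
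\[
\E\,\tau h(Q_n)=\varphi(1/n)\quad(n\ge1),\qquad\varphi(0)=\tau h(Q_\infty).
\]

Put $n_0=2D^2$, so that $d\le n_0\le N$. Chebyshev's bound on the growth of a polynomial outside an interval, applied to $p$ and $h$, gives $\|h(Q_n)\|\le h_0(C+C\|G\|)^D$. Also $\E(1+\|G\|)^{2D}\le C^D$ for $n\ge D$. By Cauchy--Schwarz, for $n\ge n_0$,
\begin{equation}\label{e:tail}
\E\big[\|h(Q_n)\|1_{\Omega_n^c}\big]\le h_0C^De^{-cn}\le h_0/n .
\end{equation}
So $|\varphi(1/n)|\le2h_0$ for all $n\ge n_0$.

On $[0,1/n_0]$, the Markov brothers' inequality gives $\max|\varphi'|\le2D^2n_0\max|\varphi|$. Every point of this interval is within $1/(2n_0^2)$ of some $1/n$ with $n\ge n_0$. Hence $\max|\varphi|\le2h_0+\frac12\max|\varphi|$, and
\[
|\varphi(1/N)-\varphi(0)|\le8D^2n_0h_0/N\le Ch_0N^{-1/5}.
\]
It remains to replace $h$ by the logarithm, using \eqref{e:tail}, and then $T_N,T_\infty$ by $T,x_d$, using \eqref{e:lip}. The latter operators differ by at most $Cd^{3/2}/q$ in norm on $\Omega_N$. Each replacement costs at most $Cd^3\eta^{-2}/q$.
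\end{proof}

Letting $N\to\infty$ in these two lemmas, with $d$ and $\eta\in(0,1]$ fixed, yields
\begin{equation}\label{e:free}
|L_\eta(x_d)-u_\eta|\le C\eta^{-3}d^{-1/2}.
\end{equation}
When $d$ grows slowly we need to let $\eta\to0$ much faster than \eqref{e:free} permits.

\begin{lemma}[\textbf{Uniformity in the Kraus Rank}]\label{l:unif}
$L_\eta(x_d)\to U_\infty(z)$ as $d\to\infty$ and $\eta\to0$ jointly, the value $\eta=0$ being allowed.
\end{lemma}
\begin{proof}
By monotonicity and \eqref{e:free}, the upper limit is at most $U_\infty(z)$. It remains to show that $\liminf_dL_0(x_d)\ge U_\infty(z)$.

\emph{Gaussian model.} Let $\cS(a)=\sum g_iag_i^*$ on $L^2(\mathcal M)$. Identify this space with the full Fock space on orthonormal vectors $\xi_i,\xi_i'$, $i\le d$, and let $\ell,\mathsf r$ denote left and right creation operators. Left multiplication by $c_i$ is $\ell(\xi_i)+\ell(\xi_i')^*$, and right multiplication by $c_i^*$ is $\mathsf r(\xi_i')+\mathsf r(\xi_i)^*$. With $\Pi a=\tau(a)1$, we have $\ell(\xi_i')^*\mathsf r(\xi_i')=\Pi+\mathsf r(\xi_i')\ell(\xi_i')^*$. Thus
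\[
d(\cS-\Pi)=\sum\ell(\xi_i)\mathsf r(\xi_i')+\sum\ell(\xi_i')^*\mathsf r(\xi_i)^*+\sum\ell(\xi_i)\mathsf r(\xi_i)^*+\sum\mathsf r(\xi_i')\ell(\xi_i')^*.
\]
The four sums have norms at most $\sqrt d,\sqrt d,1,1$. Hence $\|\cS-\Pi\|=\|\cS^*-\Pi\|\le\delta:=4d^{-1/2}$.

Write $x=x_d-z=\sum c_i\otimes g_i-z$. For $\eta>0$ put
\[
a=\eta(\tau\otimes{\rm id})(x^*x+\eta^2)^{-1},\qquad b=\eta(\tau\otimes{\rm id})(xx^*+\eta^2)^{-1}.
\]
Then $m:=\tau(a)=\tau(b)=\partial_\eta L_\eta(x_d)$.

We recall the Dyson equation \cite[Theorem 4.1.12]{Spe}. If $\omega_j$ are free standard semicircular elements and $a_0,a_j$ are self-adjoint coefficients, then $\mathcal G=(\tau\otimes{\rm id})(1\otimes a_0+\sum\omega_j\otimes a_j-i\eta)^{-1}$ satisfies $-\mathcal G^{-1}=i\eta-a_0+\sum a_j\mathcal Ga_j$. For the Hermitization of $x$, the diagonal entries of $\mathcal G$ are $ib$ and $ia$, and the equation reads
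\[
-\mathcal G^{-1}=\begin{pmatrix}i(\eta+\cS a)&z\\\bar z&i(\eta+\cS^*b)\end{pmatrix}.
\]
Taking Schur complements,
\[
b^{-1}=\eta+\cS a+|z|^2(\eta+\cS^*b)^{-1},\qquad a^{-1}=\eta+\cS^*b+|z|^2(\eta+\cS a)^{-1}.
\]
It follows that $\tau(b\,\cS a)\le1$, that $0\le|z|^2a\le\eta+\cS a$, and that $0\le|z|^2b\le\eta+\cS^*b$.

Take $d$ so large that $\delta\le\min(|z|^2/2,|z|^4/32)$. Then $|z|^2\|a\|_{2,\tau}\le\eta+m+\delta\|a\|_{2,\tau}$ gives $\|a\|_{2,\tau}\le2(\eta+m)/|z|^2$, and likewise for $b$. If $m\ge1$, then $\eta\le1/m\le m$, and so
\[
1\ge\tau(b\,\cS a)\ge m^2-\delta\|a\|_{2,\tau}\|b\|_{2,\tau}\ge m^2/2 .
\]
Thus $m\le2$ for every $\eta>0$. The same holds with $z/\kappa$ in place of $z$ if $\frac12\le\kappa\le1$. Rescaling and integrating in $\eta$,
\begin{equation}\label{e:weg}
L_0(\kappa x_d^G)\ge L_\eta(\kappa x_d^G)-4\eta,\qquad\tfrac12\le\kappa\le1 .
\end{equation}
Take $\kappa=1$, let $d\to\infty$ using \eqref{e:free}, and then let $\eta\to0$. This proves the Gaussian case.

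\emph{Haar model.} For $\eta>0$ let $f(K,K')=L_\eta(\sqrt d\sum K_i\otimes K_i')$. By the Cauchy--Binet formula, $f$ is a positive multiple of the logarithm of a sum of squared moduli of polynomials. So it is plurisubharmonic.

Let $V,V'$ be independent Haar isometries. The function $(Y,Y')\mapsto\E f(VY,V'Y')$ on $\M^2$ is plurisubharmonic, and equals $\E f(V,V')$ when $Y,Y'$ are unitary. Write contractions $Y,Y'$ in singular value form and let the singular values range over the closed unit polydisc. The maximum principle gives
\[
\E f(VY,V'Y')\le\E f(V,V')\qquad\text{if }\|Y\|,\|Y'\|\le1 .
\]
Put $\kappa=(1+C_0d^{-1/2})^{-1}$. Take $Y=(\kappa S)^{1/2}1_{\{\kappa\|S\|\le1\}}$, which is independent of $V$, and let $(V',Y')$ be an independent copy of $(V,Y)$. On $\Omega_N$ we have $VY=\sqrt\kappa\,G$. Let $N\to\infty$ with $d$ fixed. Asymptotic freeness and bounded convergence give $L_\eta(\kappa x_d^G)\le L_\eta(x_d^H)$, and this persists at $\eta=0$. Since $\|x_d^G\|_{2,\tau}=1$, \eqref{e:weg} and \eqref{e:lip} now imply, for large $d$,
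\[
L_0(x_d^H)\ge L_\eta(x_d^G)-4\eta-C\eta^{-1}d^{-1/2}.
\]
Conclude as in the Gaussian case.
\end{proof}

\begin{proof}[Proof of Claim \ref{c:B1}]
Here $\eta\ge N^{-1/500}$, so the variances in Lemma \ref{l:var} are summable. It suffices to show $\E L_\eta(T)\to U(z)$. If $d$ is fixed, this follows from Lemma \ref{l:few} and $L_\eta(x_d)\downarrow U_d(z)$. Suppose $d\to\infty$. Along those $N$ with $d>N^{1/60}$, use \eqref{e:gin} and Lemma \ref{l:many}, whose error is $O(N^{3/500-1/120})$. Along the other $N$, use Lemma \ref{l:unif} and Lemma \ref{l:few}, whose error is $O(N^{1/250-1/20})$.
\end{proof}

\section{Expansion and the Rank of Quasimodes}\label{s:exp}

In this section $\Psi(v)=\sum J_ivJ_i^*$ stands for either $\Phi$ or $\Phi^*$, so that $J_i=K_i$ or $J_i=K_i^*$.

\begin{defi}[\textbf{Admissible Pairs}]
A pair of integers $(r,y)$ is admissible if
\[
1\le r\le y\le\tfrac{29}{30}N\qquad\text{and}\qquad y(N-y)+r(y-r)\le0.9\,dr(N-y).
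\]
\end{defi}

Put $r_0=\lfloor N/(20d)\rfloor+1$ and $y_0=\lfloor N/30\rfloor$. Since $d\ge2$, the following pairs are admissible.
\begin{enumerate}
\item[(a)] $1\le r<r_0$ and $y=\lfloor0.85\,dr\rfloor$. Here $r/(N-y)\le1/38$.
\item[(b)] $1\le r\le y\le\min(\frac{61}{60}r,\frac{29}{30}N)$. Here $(y-r)/(N-y)\le1/2$.
\item[(c)] $(r_0,y_0)$. Here $y_0+r_0y_0/(N-y_0)\le N/29\le0.9\,dr_0$.
\end{enumerate}

\begin{lemma}[\textbf{Expansion}]\label{l:exp}
There is an event $\Omega_N'\subset\Omega_N$ of probability at least $1-Ce^{-cN}$ on which the following holds for both choices of $\Psi$. If $(r,y)$ is admissible and $F\subset Y\subset\C^N$ have dimensions $r$ and $y$, then
\begin{equation}\label{e:exp1}
\Tr\big(P_{Y^\perp}\Psi(P_F)\big)\ge cr .
\end{equation}
Moreover, the $N\times(d+1)r$ matrix $W_F=(\iota_F,J_1\iota_F,\dots,J_d\iota_F)$ satisfies
\begin{equation}\label{e:exp2}
s_{y+1}(W_F)^2=s_{y+1}\big(P_F+\Psi(P_F)\big)\ge c/d .
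\end{equation}
\end{lemma}
\begin{proof}
Let $f(F,Y)^2=\sum\|P_{Y^\perp}J_iP_F\|_2^2$, which is the left side of \eqref{e:exp1}. Let $m=dr(N-y)\ge N/30$. We claim that for fixed $F,Y$ and $\delta>0$,
\begin{equation}\label{e:ball}
\P\big(f(F,Y)\le\delta\sqrt r\big)\le2(C\delta)^{2m}.
\end{equation}
Indeed, $f=\|PK\iota\|_2$, where $(P,\iota)$ is $(1_d\otimes P_{Y^\perp},\iota_F)$ or $(1_d\otimes P_F,\iota_{Y^\perp})$. In the Gaussian model, $dNf^2$ is a sum of $m$ independent standard exponential variables. So the probability is at most $(\delta^2rdN)^m/m!\le(30e\delta^2)^m$. In the Haar model, $V\iota$ has the law of the isometry $\widetilde V$ in the polar decomposition of $G\iota$. This isometry is independent of $\|G\iota\|$, which is at most $C$ with probability at least $\frac12$. As $\|PG\iota\|_2\le\|P\widetilde V\|_2\|G\iota\|$, the Gaussian bound implies \eqref{e:ball}.

Next we build a net, as in \cite{Sza}. Every $y$-dimensional subspace is the image of $\C^y$ under $\exp\left(\begin{smallmatrix}0&-B^*\\B&0\end{smallmatrix}\right)$ for some $B$ with $\|B\|\le\pi/2$, and the exponential is $1$-Lipschitz on skew-Hermitian matrices. Take a $\delta$-net of such $B$ in operator norm, and repeat the construction for $r$-dimensional subspaces of each resulting space. This produces at most
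\[
(C/\delta)^{2y(N-y)+2r(y-r)}\le(C/\delta)^{1.8m}
\]
pairs, which approximate every $(P_F,P_Y)$ within $C\delta$ in operator norm.

On $\Omega_N$ we have $\sum\|BJ_iB'\|_2^2\le C\|B\|^2\|B'\|_2^2$ for all $B,B'$. A difference of two projections of rank $r$ has rank at most $2r$. So passing to the net changes $f$ by at most $C_1\delta\sqrt r$. By \eqref{e:ball}, if $\delta$ is a small enough constant, then $f>2C_1\delta\sqrt r$ on the whole net except with probability $2e^{-m}$. A union bound over $(r,y)$ and $\Psi$ proves \eqref{e:exp1}.

As a map $F\oplus F^d\to F\oplus F^\perp$,
\[
W_F=\begin{pmatrix}1&0\\0&B\end{pmatrix}\begin{pmatrix}1&B'\\0&1\end{pmatrix},\qquad\|B'\|\le C,\quad BB^*=P_{F^\perp}\Psi(P_F)P_{F^\perp}.
\]
Apply \eqref{e:exp1} with $Y$ spanned by $F$ and the top $y-r$ eigenvectors of $BB^*$ in $F^\perp$. This gives $\sum_{j>y-r}s_j(B)^2\ge cr$. At most $dr$ terms are nonzero, so $s_{y-r+1}(B)^2\ge c/d$. The triangular factor has a bounded inverse, and \eqref{e:exp2} follows.
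\end{proof}

\begin{lemma}[\textbf{Rank of Quasimodes}]\label{l:quasi}
Assume $\Omega_N'$ holds. Let $R^{-1}\le\sqrt d\,|\zeta|\le R$, $\|v\|_2=1$ and $\|(\Psi-\zeta)v\|_2\le\e$. Then
\begin{equation}\label{e:q1}
s_{r_0}(v)+\e\ge N^{-C}.
\end{equation}
If $(r,y)$ is admissible and $\rho$ is $vv^*$ or $v^*v$, then
\begin{equation}\label{e:q2}
s_r(v)^2\le Cd^2\big(s_{y+1}(\Psi(\rho))+\e^2\big).
\end{equation}
\end{lemma}
\begin{proof}
Write $\sigma_j=s_j(v)$ and $t(r)=\sum_{j>r}\sigma_j$. Let $v_r=\iota_F\Sigma\iota_E^*$ be the truncated singular value decomposition, where $\Sigma=\diag(\sigma_1,\dots,\sigma_r)$. Then
\[
(\Psi-\zeta)v_r=W_F\Delta W_E^*,\qquad\Delta=\diag(-\zeta\Sigma,\Sigma,\dots,\Sigma).
\]
The size of $\Delta$ is $m=(d+1)r\le1.5\,dr$.

Let $1\le r<r_0$ and $r'=\lceil0.95r\rceil$. Put $j=(d+1)r'$ if $d<40$, in which case $|\zeta|\ge c$. Put $j=dr'$ if $d\ge40$. In both cases $s_j(\Delta)\ge c\sigma_{r'}$ and $m-j\le0.075\,dr$. By (a) and \eqref{e:exp2}, there is $k>0.85\,dr$ with $s_k(W_F),s_k(W_E)\ge cd^{-1/2}$.

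For maps composed through an $m$-dimensional space, intersecting singular subspaces shows that $s_{i+i'-m}(BB')\ge s_i(B)s_{i'}(B')$ when $i+i'>m$. Using this twice, $W_F\Delta W_E^*$ has at least $2k+j-2m\ge dr/8$ singular values that are at least $c\sigma_{r'}/d$. Therefore
\[
cr\sigma_{r'}\le\|(\Psi-\zeta)v_r\|_1\le\sqrt N\e+Ct(r).
\]
Hence $t(r'-1)\le r\sigma_{r'}+t(r)\le C(t(r)+\sqrt N\e)$. Since $r'-1<0.95r$, the map $r\mapsto r'-1$ leads from $r_0-1$ to $0$ in $O(\log N)$ steps. So $1\le t(0)\le N^C(t(r_0-1)+\e)$. As $t(r_0-1)\le N\sigma_{r_0}$, this proves \eqref{e:q1}.

The row $J=(J_1,\dots,J_d)$ has bounded norm and $\Psi(v)=J(1_d\otimes v)J^*$. So $\Psi(v)\Psi(v)^*\le C\Psi(vv^*)$, and the quasimode equation gives $|\zeta|^2vv^*\le C\Psi(vv^*)+2\e^2$. Thus, for any $r$,
\[
\sigma_r^2\big(P_F+\Psi(P_F)\big)\le vv^*+\Psi(vv^*)\le Cd\big(\Psi(vv^*)+\e^2\big).
\]
Now \eqref{e:exp2} gives \eqref{e:q2} for $vv^*$. For $v^*v$, apply this to $v^*$, which is a quasimode at $\bar\zeta$.
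\end{proof}

The last lemma of this section will let us move $K$ off the set of isometries.

\begin{lemma}[\textbf{The Eigenvalue One}]\label{l:gap}
In the Haar model, on $\Omega_N'$, every Hermitian $B\in\M$ can be written as $B=\Phi^*(Z)-Z+\gamma1$ with $Z$ Hermitian, $\gamma\in\R$ and $\|Z\|_2+|\gamma|\le N^C\|B\|_2$.
\end{lemma}
\begin{proof}
By duality it suffices to show, for Hermitian $\rho$, that
\[
\|\rho\|_1\le N^C(\delta+|\Tr\rho|),\qquad\delta:=\|\Phi(\rho)-\rho\|_1 .
\]
After changing the sign of $\rho$ if necessary, its positive part $\rho_+$ has rank $q\le N/2$. Since $\|\rho\|_1\le2\Tr\rho_++|\Tr\rho|$, we need only bound $\Tr\rho_+$.

Let $\lambda_j=s_j(\rho_+)$ and $t(r)=\sum_{j>r}\lambda_j$. For $1\le r\le q$ put $y=\min(\lfloor\frac{61}{60}r\rfloor,q)$, and let $F\subset Y$ be spanned by the top $r$ and $y$ eigenvectors of $\rho_+$. By (b), \eqref{e:exp1}, trace preservation and $\rho\le\rho_+$,
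\[
cr\lambda_r\le\Tr\big(P_{Y^\perp}\Phi(\rho_+)\big)\le\Tr\rho_+-\Tr\big(P_Y\Phi(\rho)\big)\le t(y)+\delta .
\]
So $t(r-1)\le2r\lambda_r+t(y)\le C(t(y)+\delta)$. Start at $r=1$ and repeatedly replace $r$ by $y+1$. We reach $y=q$ in $O(\log N)$ steps, and $t(q)=0$. Hence $\Tr\rho_+=t(0)\le N^C\delta$.
\end{proof}

\section{Bound on the Least Singular Value}\label{s:lsv}

We now prove Theorem \ref{thm:lsv}. Let $z$ be uniform on $\{R^{-1}\le|z|\le R\}$ and independent of $K$. Put $\zeta=z/\sqrt d$ and $M=\Phi-\zeta$, which is almost surely invertible. We begin with a vector-valued form of a classical estimate.

\begin{lemma}[\textbf{Logarithmic Derivatives}]\label{l:logder}
Let $p$ be a polynomial on $\R$, or a trigonometric polynomial on $\R/2\pi\mathbb Z$, of degree at most $D\ge1$, with values in any complex normed space. For $\lambda>0$, the set $\{t:\|p'(t)\|>\lambda\|p(t)\|\}$ has measure at most $CD^4/\lambda$, where $C$ is absolute.
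\end{lemma}
\begin{proof}
Assume $p\not\equiv0$. Its values span a space of dimension at most $2D+1$. The coordinates $p_j$ of $p$ in an Auerbach basis of this space satisfy $|p_j|\le\|p\|$ and $\|p'\|\le\sum|p_j'|$.

In the algebraic case, $|p_j'(t)|\le D\delta^{-1}|p_j(t)|$ when $t$ is at distance at least $\delta$ from the zeros of $p_j$. So $\|p'\|\le CD^2\delta^{-1}\|p\|$ outside a set of measure $CD^2\delta$. In the trigonometric case, write $p_j(t)=e^{-iDt}q_j(e^{it})$ and argue with the zeros of $q_j$; there we may assume $\delta\le1$. Now take $\delta=CD^2/\lambda$.
\end{proof}

We use the following \emph{basic} vector fields $\partial$. One is $\partial/\partial\operatorname{Re}z$. In the Gaussian model the others are the derivatives in the real and imaginary parts of the entries of $K$. In the Haar model they generate the flows $K\mapsto e^{tB}K$, where $B$ runs over the $dN\times dN$ matrices $iE_{aa}$, $E_{ab}-E_{ba}$ and $i(E_{ab}+E_{ba})$ with $a<b$. These flows preserve Haar measure and are trigonometric polynomials of degree one.

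Consider the functions
\begin{equation}\label{e:polys}
p=\det M\qquad\text{and}\qquad p=\textstyle\bigwedge^r\big(\adj(M)E_{ab}\big),\quad1\le r,a,b\le N .
\end{equation}
Here $\adj(M)=\det(M)M^{-1}$ acts on $\M$. Thus $\adj(M)E_{ab}$ is an $N\times N$ matrix, and its exterior powers are given the operator norm. Each $p$ is a polynomial of degree at most $2N^3$ in the real coordinates of $(K,z)$.

Apply Lemma \ref{l:logder} along the flow lines and use Fubini's theorem. There are at most $N^{10}$ pairs $(p,\partial)$, and a Gaussian coordinate has density at most $N^{3/2}$. So with probability at least $1-N^{-4}$,
\begin{equation}\label{e:stable}
\|\partial p\|\le N^{30}\|p\|\qquad\text{for all $p$ in \eqref{e:polys} and all basic $\partial$.}
\end{equation}

The rest of the argument is deterministic. Fix $(K,z)$ such that $M$ is invertible and both $\Omega_N'$ and \eqref{e:stable} hold. Fix $a,b$ and put
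\[
u=\adj(M)E_{ab},\qquad v=u/\|u\|_2,\qquad\e=\|Mv\|_2=\|M^{-1}E_{ab}\|_2^{-1}.
\]
Our goal is $\e\ge N^{-C}$. Let $\sigma_j=s_j(v)$, and express matrices in bases of left and right singular vectors of $v$. Let $\pi_r$ be the orthogonal projection of $\M$ that keeps the entries with both indices greater than $r$.

\begin{defi}[\textbf{Tame Matrices}]
A matrix $x\in\M$ is tame, with exponent $C$, if $x=Mx'+x''$, where
\[
\|x''\|_2\le N^C\e,\qquad\|\pi_rx'\|_2\le N^C\sigma_{r+1}\quad\text{for }0\le r\le\min(\rank v,N-1).
\]
\end{defi}

The case $r=0$ gives $\|x'\|_2\le N^C$. A linear combination of polynomially many tame matrices, with polynomially bounded complex coefficients, is tame with a larger exponent. All exponents below depend only on $R$.

\begin{claim}[\textbf{Basic Directions}]\label{c:basic}
For every basic $\partial$, the matrix $(\partial M)v$ is tame. In particular, $v$ is tame.
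\end{claim}
\begin{proof}
Differentiate $Mu=(\det M)E_{ab}$ and put $\dot v=\partial u/\|u\|_2$. By \eqref{e:stable} for $\det M$,
\[
\|(\partial M)v+M\dot v\|_2\le N^{30}\e .
\]
Let $r\le\rank v$ and $i,j>r$. Freeze the singular bases and the number $\|u\|_2$ at the given point. Let $m_0$ be the leading $r\times r$ minor of $u/\|u\|_2$, with $m_0=1$ if $r=0$. Let $m_1$ be the minor obtained by adding row $i$ and column $j$. At the given point this submatrix is diagonal, so
\[
\partial m_1=\sigma_1\cdots\sigma_r\,\dot v_{ij}+\delta_{ij}\sigma_i\,\partial m_0 .
\]
Minors are entries of exterior powers, and $\|\bigwedge^rv\|=\sigma_1\cdots\sigma_r$. Thus \eqref{e:stable} gives
\[
|\partial m_0|\le N^{30}\sigma_1\cdots\sigma_r,\qquad|\partial m_1|\le N^{30}\sigma_1\cdots\sigma_{r+1}.
\]
Hence $|\dot v_{ij}|\le2N^{30}\sigma_{r+1}$, and we may take $x'=-\dot v$. For $\partial=\partial/\partial\operatorname{Re}z$ we have $(\partial M)v=-d^{-1/2}v$.
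\end{proof}

Define a linear map $\cD:\M^d\oplus\M^d\to\M$ by
\[
\cD(H,H')=\sum_i\big(H_ivK_i^*+K_ivH_i'\big).
\]

\begin{claim}[\textbf{All Directions}]\label{c:all}
The image of the unit ball under $\cD$ consists of tame matrices.
\end{claim}
\begin{proof}
Let $\cD_0(H)=\sum(H_ivK_i^*+K_ivH_i^*)$. This is the derivative of $\Phi$ in the direction $H$, applied to $v$. Each of its two sums is a linear combination of $\cD_0(H)$ and $\cD_0(iH)$. So it suffices to show that $\cD_0(H)$ is tame when $\|H\|_2\le1$. In the Gaussian model this follows at once from Claim \ref{c:basic}.

In the Haar model, use Lemma \ref{l:gap} to write $\frac12(K^*H+H^*K)=\Phi^*(Z)-Z+\gamma1$. Put
\[
H_i^0=ZK_i-K_iZ+\gamma K_i,\qquad H^1=H-H^0 .
\]
Then $K^*H^0=\Phi^*(Z)-Z+\gamma1$, so $K^*H^1$ is skew-Hermitian. Consequently $H^1=BK$, where
\[
B=H^1K^*-K(H^1)^*-K(K^*H^1)K^*
\]
is skew-Hermitian and $\|B\|_2\le N^C$. By Claim \ref{c:basic}, $\cD_0(H^1)$ is tame.

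Writing $\{Z,v\}=Zv+vZ$, a direct computation gives
\[
\cD_0(H^0)=-M\{Z,v\}+\{Z,Mv\}+2\gamma Mv+2\gamma\zeta v .
\]
The first term is tame because $\|\pi_r\{Z,v\}\|_2\le2\|Z\|_2\sigma_{r+1}$. The next two have norm at most $N^C\e$. The last is tame by Claim \ref{c:basic}.
\end{proof}

\begin{claim}[\textbf{Nearly Full Rank}]\label{c:full}
With $r_1=\lfloor\frac{29}{30}N\rfloor+1$, we have $\sigma_{r_1}+\e\ge N^{-C}$.
\end{claim}
\begin{proof}
Let $(r,y)$ be admissible and put $k=N^2-(N-y)^2$. Apply Claim \ref{c:all} with the projection $\pi_{y'}$, where $y'=\min(y,\rank v)$. Note that $\sigma_{y'+1}=\sigma_{y+1}$. We find that $\cD$ maps the unit ball to within $N^C(\sigma_{y+1}+\e)$ of the subspace $M(\ker\pi_{y'})$, whose dimension is at most $k$. Hence
\[
s_{k+1}(\cD)\le N^C(\sigma_{y+1}+\e).
\]
On the other hand,
\begin{equation}\label{e:DD}
\cD\cD^*x=\Phi(vv^*)\,x+x\,\Phi(v^*v).
\end{equation}
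The eigenvalues of this operator are $s_i(\Phi(vv^*))+s_j(\Phi(v^*v))$ for $1\le i,j\le N$. There are $N^2-(N-y-1)^2\ge k+1$ pairs with $\min(i,j)\le y+1$. So \eqref{e:q2} gives $\sigma_r^2\le Cd^2(s_{k+1}(\cD)^2+\e^2)$. Therefore
\[
\sigma_r\le N^C(\sigma_{y+1}+\e)\qquad\text{for every admissible }(r,y).
\]
By (c), this takes us from $r_0$ to $y_0+1>N/30$. By (b), each further step multiplies the index by at least $\frac{61}{60}$ or reaches $r_1$. The number of steps is bounded by an absolute constant, so $\sigma_{r_0}\le N^C(\sigma_{r_1}+\e)$. Now use \eqref{e:q1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lsv}]
Since $M$ and $M^*$ have the same singular values, there is $w$ with $\|w\|_2=1$ and $\|M^*w\|_2\le\e$. Every tame $x$ satisfies $|\langle x,w\rangle|\le N^C\e$. So Claim \ref{c:all} gives $\|\cD^*w\|_2\le N^C\e$, and by \eqref{e:DD},
\[
\Tr\big(vv^*\,\Phi^*(ww^*)\big)=\Tr\big(w^*\Phi(vv^*)w\big)\le N^C\e^2 .
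\]
As $r_1+(y_0+1)>N$, the span of the top $r_1$ eigenvectors of $vv^*$ meets the span of the top $y_0+1$ eigenvectors of $\Phi^*(ww^*)$ nontrivially. Hence
\begin{equation}\label{e:last}
\sigma_{r_1}^2\;s_{y_0+1}\big(\Phi^*(ww^*)\big)\le N^C\e^2 .
\end{equation}
Lemma \ref{l:quasi}, applied to $\Phi^*$, $\bar\zeta$, $w$ and the pair (c), gives $s_{y_0+1}(\Phi^*(ww^*))+\e^2\ge N^{-C}$.

Suppose $\e\le N^{-C_1}$ with $C_1$ large. By the last bound and Claim \ref{c:full}, the left side of \eqref{e:last} is at least $N^{-C}$, with $C$ independent of $C_1$. This contradicts \eqref{e:last} once $C_1$ is large enough.

Thus $\|M^{-1}E_{ab}\|_2\le N^{C_1}$ for all $a,b$, and $s_\cN(T-z)=\sqrt d\,s_\cN(M)>N^{-C_1-1}$. The exceptional set of $(K,z)$ has probability at most $N^{-4}+Ce^{-cN}$, which proves the theorem with $\beta=C_1+1$.
\end{proof}

\section{Almost Sure Convergence}\label{s:end}

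\begin{proof}[Proof of Theorem \ref{thm:main}]
Sum the bound of Theorem \ref{thm:lsv} over $N$, for each integer $R\ge2$. By Fubini's theorem and the Borel--Cantelli lemma, for almost every $z$ there is $\beta$ such that almost surely $s_\cN(T-z)\ge N^{-\beta}$ for all large $N$.

By Claim \ref{c:B1}, for almost every $z$ both $B_1$ and $L_{\eta_N}(T)-L_{\eta_N^2}(T)$ tend to zero almost surely. Claim \ref{c:B23} then shows that $B_2$ and $B_3$ do too. Hence $U_{\mu_N}(z)\to U(z)$ almost surely.

Schur's inequality and Lemma \ref{l:norm} give $\int|w|^2d\mu_N\le\|T\|_{2,\tau}^2\le C$ for all large $N$, almost surely. Proposition \ref{p:pot} now proves (i) and (ii).

By (ii), the second moments of the $\nu_d$ are bounded by the same constant. Lemma \ref{l:unif} with $\eta=0$ gives $U_d\to U_\infty$ almost everywhere. So Proposition \ref{p:pot} also shows that $\nu_d\to\nu_\infty$.
\end{proof}

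\begin{proof}[Proof of Theorem \ref{thm:circ}]
The normalized count is $\mu_N(\Lambda)$ in the Haar model, and $\nu_\infty(\partial\Lambda)=0$. Apply Theorem \ref{thm:main}(i) and the portmanteau theorem.
\end{proof}

\end{document}
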